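# Failure of Hölder continuity for multi-frequency analytic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For analytic quasi-periodic Schrödinger operators with one Diophantine frequency, the Lyapunov exponent and the integrated density of states are Hölder continuous wherever the exponent is positive. With several frequencies only a weaker modulus of continuity was known. We show that Hölder continuity is false for every Diophantine frequency vector of dimension at least two, and that it fails for generic analytic potentials.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Fix a Diophantine vector $\omega$, so that $\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge c|k|^{-\tau}$ for $k\in\mathbb Z^d\setminus\{0\}$. For $\rho>0$, let $\mathcal A_\rho$ be the Banach space of real functions on $\mathbb T^d$ with a bounded holomorphic extension to $|\operatorname{Im}x|<\rho$, with supremum norm $\|\cdot\|_\rho$. For $v\in\mathcal A_\rho$ put
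$$(H(v,x)\psi)(j)=\psi(j+1)+\psi(j-1)+v(x+j\omega)\psi(j),\qquad j\in\mathbb Z .$$
Write $\Sigma_v$ for the spectrum, $L_v(E)$ for the Lyapunov exponent, $\nu_v$ for the density of states measure, and $N_v(E)=\nu_v((-\infty,E])$.

**Known results.** Goldstein and Schlag [GS] introduced the Avalanche Principle to study $L_v$ and $N_v$ on compact intervals where $L_v>0$.

* For $d=1$ they proved Hölder continuity under a strong Diophantine condition. You and Zhang [YZ] extended this to all Diophantine frequencies; see also Han and Schlag [HS]. Ye and You [YY] recently constructed, for each $k$, a potential with exact local Hölder exponent $1/(2k)$ at a spectral edge.
* For $d\ge2$ they obtained only the weak Hölder modulus $\exp(-|\log|E-E'||^{c})$. This was extended to more general cocycles by Duarte and Klein [DK] and Powell [P].

Counterexamples to Hölder regularity are known for non-analytic cocycles [WY] and for Liouville frequencies [ALSZ]. To my knowledge, it has remained open since [GS] whether Hölder continuity holds for $d\ge2$. Recent accounts of the state of the art are in [P, CSZ].

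**New results.** The answer is negative. Call $E\in\Sigma_v$ an *edge* if it is an endpoint of a component of $\mathbb R\setminus\Sigma_v$. In particular $\min\Sigma_v$ and $\max\Sigma_v$ are edges.

**Theorem 1.** *Let $d\ge2$, let $\omega$ be Diophantine, and let $\rho>0$. There is a residual set $\mathcal R\subset\mathcal A_\rho$ with the following property. If $v\in\mathcal R$ and $E$ is an edge with $L_v(E)>0$, then neither $N_v$ nor $L_v$ is Hölder continuous, with any exponent, on any neighbourhood of $E$.*

For nonconstant analytic $v$, one has $\inf_E L_{\lambda v}(E)>0$ for all large $\lambda$ [B]. Choose a nonconstant $v$ in the residual set $\bigcap_{k\ge1}k^{-1}\mathcal R$. Then for every large integer $k$, the potential $kv$ has uniformly positive Lyapunov exponent, and neither $L_{kv}$ nor $N_{kv}$ is Hölder.

Theorem 1 follows from a perturbation result.

**Theorem 2.** *Let $d,\omega,\rho$ be as above, let $v\in\mathcal A_\rho$, and let $E$ be an edge with $L_v(E)>0$. For each integer $M\ge3$ there are $u_j\to v$ in $\mathcal A_\rho$ and positive $h_j\to0$ such that*
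$$\nu_{u_j}([E-h_j,E+h_j])\ge h_j^{5d/M}.$$

We do not determine the optimal modulus of continuity, nor the regularity away from edges.

**Method.** We start from the idea of Oregón-Reyes [O]: a matrix product is a chain in the hyperbolic plane, and the Avalanche Principle says that a chain with small Gromov products is almost straight. We use it in the contrapositive. At a spectral energy with positive exponent, the chain must fold back on itself at arbitrarily large scales. Each fold gives a very accurate approximate eigenfunction.

When $d\ge2$, a small analytic perturbation places any fixed number of copies of a fold along one orbit. We tune their interaction so that an eigenvalue becomes flat to order $M$ as a function of the phase.

## 2. Preliminaries

We use the following standard facts [DF].

* The spectrum of $H(v,x)$ is independent of $x$.
* The measure $\nu_v$ has no atoms. For every $x$, it is the limit of the normalized eigenvalue counting measures of the restrictions $H_I(v,x)$ to long intervals $I$.
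* The Thouless formula $L_v(z)=\int\log|z-\lambda|\,d\nu_v(\lambda)$ holds.
* If the transfer matrices at $E$ grow exponentially, uniformly in $x$, then $E\notin\Sigma_v$ (Johnson's theorem).

### Theorem 2 implies Theorem 1

For an open interval $J$ with rational endpoints and an integer $k\ge1$, let $\mathcal F_{J,k}$ consist of those $v$ with $|N_v(E)-N_v(E')|\le k|E-E'|^{1/k}$ on $J$. This set is closed, because $N_v(E)$ is continuous in $v$. Let $\mathcal R$ be the complement of the union of the boundaries of these sets. It is residual.

If $v\in\mathcal R$ and $N_v$ is Hölder near $E$, then $v$ is interior to some $\mathcal F_{J,k}$ with $E\in J$. If $E$ is an edge with $L_v(E)>0$, this contradicts Theorem 2 with $M>5dk$.

By the Thouless formula, $L_v$ on the upper half-plane is the Poisson integral of $L_v|_{\mathbb R}$, and
$$L_v(E'+ih)-L_v(E')\ge\tfrac12(\log2)\,\nu_v([E'-h,E'+h]).$$
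So Hölder continuity of $L_v$ near $E$ would imply that of $N_v$. ∎

### Equidistribution

There is $\varepsilon_0\in(0,1/(2d))$ such that:

* **(D1)** $\operatorname{dist}(j\omega,0)\ge c|j|^{-\tau}$ for $j\ne0$.
* **(D2)** $\bigl|\frac1N\sum_{j=1}^Nf(x+j\omega)-\int f\bigr|\le CN^{-\varepsilon_0}\operatorname{Lip}f$.
* **(D3)** For large $N$, every ball of radius $s=N^{-\varepsilon_0}$ contains at least one and at most $CNs^d$ of any $N$ consecutive points of an orbit.

For (D2), approximate $f$ by a Fejér mean and sum geometric series. Applying (D2) to tent functions and then decreasing $\varepsilon_0$ gives (D3).

### Schur complements

Let $\Lambda$ be a finite interval with potential $V$, and let $k$ be an interior site. Suppose $H_{\Lambda_\pm}-E$ is invertible on both components $\Lambda_\pm$ of $\Lambda\setminus\{k\}$. There are a unique vector $\psi$ on $\Lambda$ and a unique number $f$ with
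$$\psi(k)=1,\qquad (H_\Lambda-E)\psi=f\delta_k.$$
We call them the *Schur vector* and *Schur value* at $k$. Explicitly,
$$\psi|_{\Lambda_\pm}=-(H_{\Lambda_\pm}-E)^{-1}\delta_{k\pm1},\qquad f=V(k)-E+\psi(k-1)+\psi(k+1).$$
Cramer's rule, and differentiation of $f=\langle\psi,(H_\Lambda-E)\psi\rangle$, give
$$|\psi(\text{outer endpoint of }\Lambda_\pm)|=|\det(H_{\Lambda_\pm}-E)|^{-1},\qquad df=\sum_j\psi(j)^2\,dV(j).\tag{1}$$

### Gradients at an edge

Let $E$ be an edge, and let $\varphi$ be a real unit vector with $\|(H(v,x)-E)\varphi\|\le\epsilon\le1$. Then
$$g:=\sum_j\varphi(j)^2\nabla v(x+j\omega)\quad\text{satisfies}\quad |g|\le C\sqrt\epsilon.\tag{2}$$
Indeed, suppose the gap lies to the right of $E$. Then $\lambda-E\le C(\lambda-E)^2$ on $\Sigma_v$. The spectral theorem gives
$$g\cdot y-\epsilon-C|y|^2\le\langle\varphi,(H(v,x+y)-E)\varphi\rangle\le C(\epsilon+C|y|)^2 .$$
Take $y$ of length $\sqrt\epsilon$ in the direction of $g$. A gap on the left is treated by reversing signs.

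## 3. Four lemmas

### Folds

**Lemma 1.** *Suppose $E\in\Sigma_v$, $L=L_v(E)>0$ and $0<\beta<1$. For arbitrarily large $\ell$ there are a phase $x_*$, integers $-\ell\le j_-<0<j_+\le\ell$, and a real solution of $H(v,x_*)\psi=E\psi$ such that*
$$\psi(0)=1=\max_{[j_-,j_+]}|\psi|,\qquad |\psi(j_\pm)|,\ |\psi(j_\pm\pm1)|\le e^{-\ell^\beta}.$$

*Proof.* Let $A_j(x)\in SL_2(\mathbb R)$ be the transfer matrix taking $(\psi(0),\psi(-1))$ to $(\psi(j),\psi(j-1))$. As in [O], form the chain $p_j=A_j(x)^{-1}\mathbf i$ in the hyperbolic plane. Then $d_{\mathbb H}(p_j,p_k)=2\log\|A_jA_k^{-1}\|$. The Gromov product of $p_{-n}$ and $p_n$ at $p_0$ is
$$G_n(x)=\log\|A_n(x)\|+\log\|A_n(x-n\omega)\|-\log\|A_{2n}(x-n\omega)\|.$$
Fix $\beta'\in(\beta,1)$. We claim that $\max_xG_n(x)>n^{\beta'}$ for infinitely many $n$.

Suppose not. For large $q$ and $n=2^kq$, summing the losses over all dyadic junctions gives
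$$\log\|A_n(x)\|\ge\sum_{j=0}^{2^k-1}\log\|A_q(x+jq\omega)\|-Cnq^{\beta'-1}.$$
Fix $q$ with $Cq^{\beta'-1}\le L/4$. Translation by $q\omega$ is uniquely ergodic, and $\int\log\|A_q\|\ge qL$. Hence, for large $k$, we have $\log\|A_n(x)\|\ge nL/2$ for all $x$.

The hyperbolic Avalanche Principle [O] has the following consequence. If a chain has $r$ steps of length at least $a$, all its consecutive Gromov products are at most $b$, and $a-2b$ exceeds an absolute constant, then its endpoints are at distance at least $r(a-2b-1)$. Apply this to $p_0,p_n,\dots,p_{rn}$ with $a=nL$ and $b=n^{\beta'}$. We get uniform exponential growth, contradicting $E\in\Sigma_v$. This proves the claim.

Now take $n,x$ with $G=G_n(x)>n^{\beta'}$. By thinness of triangles, the points at distance $G$ from $p_0$ on the geodesics $[p_0,p_n]$ and $[p_0,p_{-n}]$ are a bounded distance apart. A geodesic lies within $O(\log n)$ of any path of length $O(n)$ with the same endpoints [BH, III.H.1.6]. Since the chain has bounded steps, there are $-n\le i_-\le0\le i_+\le n$ with
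$$\|A_{i_+}\|\ge n^{-C}e^{G/2},\qquad \|A_{i_-}A_{i_+}^{-1}\|\le n^C.$$

Take as initial condition the unit vector most contracted by $A_{i_+}$. The resulting solution has modulus at most $n^{2C}e^{-G/2}$ at the four sites $i_\pm$, $i_\pm-1$. Its maximum modulus on $[i_--1,i_+]$ is at least $2^{-1/2}$. Translate a maximum point to $0$, normalize, and put $\ell=2n$. ∎

### Vanishing on an orbit segment

The next lemma needs $d\ge2$ to obtain $\gamma<1$.

**Lemma 2.** *There is $\gamma\in(0,1)$ such that the following holds for large $\ell$. For each nonempty $S\subset\{x+j\omega:|j|\le\ell\}$ there is a real trigonometric polynomial $W_S$ with*
$$\|W_S\|_\rho\le1,\qquad W_S|_S=0,\qquad W_S(z)\ge e^{-\ell^\gamma}\operatorname{dist}(z,S)^2\quad(z\in\mathbb T^d).$$

*Proof.* Put $s=(2\ell+1)^{-\varepsilon_0}$. By (D3), a ball of radius $s$ contains at most $R=\lceil C\ell s^d\rceil$ points of $S$. Fix $z\notin S$. We construct a product of trigonometric polynomials, each bounded by $1$ on $\mathbb T^d$, that vanishes on $S$ and is not too small at $z$.

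For each $p\in S$ within distance $s$ of $z$, take the factor $y\mapsto(e^{2\pi i(y_k-p_k)}-1)/2$. Choose the coordinate $k$ so that its modulus at $z$ is at least $c\operatorname{dist}(z,p)$. By (D1), all but at most one of these distances exceed $c\ell^{-\tau}$.

Greedy colouring splits the remaining points into at most $R$ classes, each $s$-separated. For such a class $S'$, the set $S'\cup\{z\}$ is also $s$-separated. Consider
$$\mathcal K(y)=\prod_{k=1}^d\left(\frac{\sin\pi(2q+1)y_k}{(2q+1)\sin\pi y_k}\right)^{d+1}.$$
It satisfies $\mathcal K(0)=1$ and $|\mathcal K(y)|\le\min\{1,C(q\operatorname{dist}(y,0))^{-d-1}\}$. For $q=\lceil C'/s\rceil$ with $C'$ large, the matrix $(\mathcal K(p-p'))_{p,p'\in S'\cup\{z\}}$ is within $1/2$ of the identity as an operator on $\ell^1$. So some combination of the translates $\mathcal K(\cdot-p)$, with coefficients of $\ell^1$-norm at most $1$, vanishes on $S'$ and equals $1/2$ at $z$. Take one such factor for each class.

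The product $f_z$ vanishes on $S$, is bounded by $1$, and satisfies
$$\deg f_z\le D:=\lceil C\ell^{1-\varepsilon_0(d-1)}\rceil,\qquad |f_z(z)|\ge e^{-CR\log\ell}\operatorname{dist}(z,S).$$
Let $(f_k)$ be an $L^2$-orthonormal basis of the complex trigonometric polynomials of degree at most $D$ that vanish on $S$. Put $W=\sum|f_k|^2$. Cauchy–Schwarz gives $W(z)\ge|f_z(z)|^2$. Also $\|W\|_\rho\le e^{CD}$, since $W$ has degree at most $2D$ and $W\le(2D+1)^d$. Thus $W_S=W/\|W\|_\rho$ works for any $\gamma\in(1-\varepsilon_0(d-1),1)$. ∎

Since $W_S\ge0$, its gradient also vanishes on $S$.

### Nonresonant determinants

**Lemma 3.** *Fix $v,E$ and $c,C>0$. Suppose $|I|=N$, $\|u-v\|_\infty\le N^{-c}$ and $\|(H_I(u,x)-E)^{-1}\|\le N^C$. Then, uniformly in real $u$ and $x$,*
$$\log|\det(H_I(u,x)-E)|=NL_v(E)+o(N).$$

*Proof.* Let $\mu$ be the normalized eigenvalue counting measure of $H_I(u,x)$. We first show that, for some $b>0$ and all Lipschitz $\phi$,
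$$\Bigl|\int\phi\,d\mu-\int\phi\,d\nu_v\Bigr|=O(N^{-b}\operatorname{Lip}\phi).\tag{3}$$
Normalize $\operatorname{Lip}\phi=1$ and $\phi(E)=0$. Replacing $u$ by $v$ costs at most $N^{-c}$. By Lidskii's inequality, deleting one bond changes $\operatorname{tr}\phi(H_I)$ by at most $2$.

Cut $I$ into blocks of length $q$, and average over the $q$ possible offsets. With $\phi_q(x)=q^{-1}\operatorname{tr}\phi(H_{[1,q]}(v,x))$, we obtain
$$\frac1N\operatorname{tr}\phi(H_I(v,x))=\frac1N\sum_{j\in I}\phi_q(x+j\omega)+O\Bigl(\frac1q+\frac qN\Bigr).$$
Letting $N\to\infty$ shows that $\int\phi_q=\int\phi\,d\nu_v+O(1/q)$. Since $\operatorname{Lip}\phi_q\le\operatorname{Lip}v$, taking $q=\lfloor\sqrt N\rfloor$ and using (D2) proves (3).

Put $\eta=N^{-b/2}$. By (3) and the Thouless formula,
$$\int\log\max(|\lambda-E|,\eta)\,d\mu=L_v(E)+o(1).$$
Removing the truncation changes the integral by at most
$$C\log N\cdot\mu([E-\eta,E+\eta])\le C\log N\,\bigl(\nu_v([E-2\eta,E+2\eta])+O(N^{-b/2})\bigr).$$
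This tends to zero, because $\log|\lambda-E|$ is $\nu_v$-integrable. ∎

### Products with a flat entry

Write
$$Y(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}=Y(a)Y(0)^3 .$$
Let $\mathcal J$ be the algebra $\mathbb R[t_1,\dots,t_d]$ modulo terms of degree at least $M$, and put $p=\dim\mathcal J$. The next proof is a version of the argument behind Chow's accessibility theorem.

**Lemma 4.** *There is a finite product $\Phi(s,t)$ of matrices $Y(a)$, each argument being a real constant, one of the variables $s_1,\dots,s_p$, or one of $\pm t_1,\dots,\pm t_d$, such that the map*
$$\mathbb R^p\ni s\longmapsto\Phi_{11}(s,\cdot)\in\mathcal J$$
*vanishes at $0$ and has invertible derivative there.*

*Proof.* Let $\Gamma$ be the set of products of matrices $Y(a)$ with $a$ constant or $a=\pm t_k$. It is a group, because $Y(0)^4=I$ and $Y(a)^{-1}=Y(0)^3Y(-a)Y(0)^3$. It contains $SL_2(\mathbb R)$.

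Put $\mathsf e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\mathsf h=\operatorname{diag}(1,-1)$. The real span $\mathcal V\subset\mathfrak{sl}_2(\mathcal J)$ of the $\Gamma$-conjugates of $\mathsf e$ is invariant under conjugation by $\Gamma$ and contains $\mathfrak{sl}_2(\mathbb R)$. If it contains $q\,\mathfrak{sl}_2(\mathbb R)$ for a monomial $q$, then it contains
$$U(t_k)\,q\mathsf h\,U(-t_k)-q\mathsf h=-2t_kq\,\mathsf e,$$
and hence $t_kq\,\mathfrak{sl}_2(\mathbb R)$. Thus $\mathcal V=\mathfrak{sl}_2(\mathcal J)$.

Choose $X_1,\dots,X_p\in\Gamma$ so that the entries $(X_j\mathsf eX_j^{-1})_{21}$ form a basis of $\mathcal J$. Set
$$\Phi=Y(0)\prod_{j=1}^pX_jU(s_j)X_j^{-1}.$$
At $s=0$ we have $\Phi_{11}=0$ and $\partial_{s_j}\Phi_{11}=-(X_j\mathsf eX_j^{-1})_{21}$. ∎

We need an expanded form of $\Phi$. Put $\Delta(a)=Y(a)Y(1/a)Y(a)=-\operatorname{diag}(a,1/a)$. If vectors $\xi_i\in\mathbb R^d$ and numbers $\mu_i>0$ satisfy $\sum_{i=1}^{2d}\mu_i\,\xi_i\cdot t=\pm t_k$, then
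$$Y(\pm t_k)=\Bigl(\prod_{i=1}^{2d}\Delta(\mu_i^{1/2})\,Y(\xi_i\cdot t)\,Y(0)^3\,\Delta(\mu_i^{-1/2})\Bigr)Y(0).\tag{4}$$
Indeed, the $i$th term of the product equals $U(\mu_i\,\xi_i\cdot t)$.

Substitute (4) for every factor $Y(\pm t_k)$ of $\Phi$. This writes $\Phi$ as a product of $m$ matrices $Y(\cdot)$. Call the positions of the factors $Y(\xi_i\cdot t)$ *active*, and the other positions *passive*. Active positions come in *groups* of $2d$. Put $\kappa_i=2$ at active positions and $\kappa_i=1$ at passive ones.

The number $m$, the groups and the $\kappa_i$ depend only on $d$ and $M$. The values $\xi_i,\mu_i$ will be chosen later.

## 4. Proof of Theorem 2

Fix $v,E,M$, and the resulting $m$ and $\kappa_i$. Put $L=L_v(E)$. Choose
$$\max(\gamma,1/2)<\sigma<\beta<1 .$$
Let $\ell\to\infty$ through the values given by Lemma 1, and set $K=e^{\ell^\sigma}$. Constants never depend on $\ell$. A quantity is *negligible* if it is $O(K^{-q})$ for every $q$.

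### Step 1. A fold with nonresonant sides

Take $x_*,\psi$ from Lemma 1. The solution with values $0,1$ at the sites $0,1$ has value $\det(E-H_{[1,j]})$ at $j+1$. Its Wronskian with $\psi$ has modulus $1$. Hence one of the intervals $[1,j_+]$, $[1,j_+-1]$, which we call $B_+$, satisfies
$$|\det(H_{B_+}(v,x_*)-E)|\ge\tfrac12e^{\ell^\beta}.$$
Choose $B_-$ symmetrically, and put $B=B_-\cup\{0\}\cup B_+$. At the two sites adjacent to $B$ we have $|\psi|\le e^{-\ell^\beta}$.

Let $\lambda_k$ be the eigenvalues of the two matrices $H_{B_\pm}(v,x_*)-E$. There are at most $2\ell$ of them, all nonzero. Choose $\eta\in[K^{-2},K^{-1}]$ at random, with $\log\eta$ uniformly distributed.

The probability that $|\lambda_k+\eta|<\eta/\ell$ for some $k$ is $O(\ell^{-\sigma})$. Since $\int_0^2|\log|1-t||\,dt/t<\infty$, the expectation of $\sum_k\log^-|1+\eta/\lambda_k|$ is $O(\ell^{1-\sigma})$. As $1-\sigma<\beta$, we can fix $\eta$ such that
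$$\|(H_{B_\pm}(v+\eta,x_*)-E)^{-1}\|\le\ell/\eta\le K^3,\qquad |\det(H_{B_\pm}(v+\eta,x_*)-E)|\ge e^{\ell^\beta/2}.\tag{5}$$

Write $f_u(x)$ for the Schur value of $H_B(u,x)$ at $0$. Let $\psi'$ be the Schur vector of $H_B(v+\eta,x_*)$. On $B_\pm$,
$$(H_{B_\pm}(v+\eta,x_*)-E)(\psi'-\psi)=-\eta\psi+O(e^{-\ell^\beta}).$$
By (5), $1\le\|\psi'\|\le C\ell^{3/2}$. Pairing the defining equation of $\psi'$ with $\psi|_B$ gives $|f_{v+\eta}(x_*)|\le C\ell^2\eta$.

By (1) and (5), the endpoint values of $\psi'$ are negligible. Extending $\psi'$ by zero, we obtain $\|(H(v,x_*)-E)\psi'\|\le C\ell^2\eta$. Now (1) and (2) give
$$|f_{v+\eta}(x_*)|+|\nabla f_{v+\eta}(x_*)|\le C\ell^4K^{-1/2}.\tag{6}$$
This is the only use of the assumption that $E$ is an edge.

### Step 2. Many copies of the fold

Let $S=\{x_*+j\omega:j\in B\setminus\{0\}\}$. Suppose $\|u-v\|_\rho\le1$ and $u=v+\eta$ on $S$. For complex $x$ with $|x-x_*|\le K^{-4}$, a Neumann series and (5) give
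$$\|(H_{B_\pm}(u,x)-E)^{-1}\|\le2K^3,\qquad |\det(H_{B_\pm}(u,x)-E)|^{-1}\ \text{is negligible}.\tag{7}$$
On this ball $f_u$ is holomorphic and $O(K^3)$. On the ball of half the radius, its derivatives up to order three are therefore at most $K^C$, uniformly in $u$.

Put $P=W_S/W_S(x_*)$. Lemma 2 and (D1) give $\|P\|_\rho\le K^{o(1)}$. The function $P^2$ equals $1$ at $x_*$ and vanishes to order four on $S$. Multiplying $P^2$ by quadratic polynomials in the functions $\sin2\pi(x_k-x_{*,k})$, we can realize any real 2-jet at $x_*$. The norm of the resulting function is at most $K^{o(1)}$ times the size of the jet. Adding it to $u$ adds exactly that jet to the 2-jet of $f_u$ at $x_*$.

Choose $\mu\in[0,K^{-1}]$ so that all eigenvalues of $\mathcal H=\nabla^2f_{v+\eta}(x_*)+\mu I$ have modulus at least $(4dK)^{-1}$. There is a real matrix $T$ with $\|T\|,\|T^{-1}\|\le K^C$ such that
$$Q(z):=\tfrac12\langle\mathcal HTz,Tz\rangle=\sum_{k=1}^d\pm z_k^2 .$$
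Pass to a subsequence on which $Q$ is fixed. Let $\epsilon\in\{1,-1\}$ be a value of $Q$ on $\mathbb R^d$.

Put $r=K^{-C_0}$, with $C_0$ large. By (6) and the preceding construction, there is a potential $v_1$, equal to $v+\eta$ on $S$, such that $\|v_1-v\|_\rho\le K^{-1/3}$ and $f:=f_{v_1}$ satisfies
$$f(x_*)=-\epsilon r^2,\qquad\nabla f(x_*)=0,\qquad\nabla^2f(x_*)=\mathcal H .$$
Taylor's formula gives
$$r^{-2}f(x_*+rTz)\longrightarrow Q(z)-\epsilon\quad\text{locally uniformly on }\mathbb C^d.\tag{8}$$

The real cone $\{\epsilon Q>0\}$ is open and nonempty, and $d\ge2$. We can therefore fix distinct real points $z_1,\dots,z_m$ on $\{Q=\epsilon\}$ such that the points indexed by each group are a basis of $\mathbb R^d$ together with its negatives. The gradients $\nabla Q(z_i)$ have the same property.

For $g\in\mathbb R^d$ write $\widehat g=r^{-1}T^{\mathsf T}g$. Since $\nabla Q(z_i)\ne0$, (8) yields real points $y_i=x_*+rT(z_i+o(1))$ with
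$$f(y_i)=0,\qquad\widehat{\nabla f(y_i)}=\nabla Q(z_i)+o(1).\tag{9}$$
For $C_0$ large, these points lie within $K^{-5}$ of $x_*$. They are $K^{-C}$-separated. Together with (D1), this gives
$$\operatorname{dist}(y_i,y_{i'}+j\omega)\ge K^{-C}\qquad(j\in B,\ (i',j)\ne(i,0)).\tag{10}$$

### Step 3. Placing the copies on one orbit

Let $n=\lceil K^{C_1}\rceil$, where $C_1\ge1$ will be large. By (D3), applied to windows of length $\lfloor\sqrt n\rfloor$, we can choose integers $k_0<\dots<k_{m+1}$ as follows. For $1\le i\le m$, the point $x_i=k_i\omega$ is within $n^{-\varepsilon_0/3}$ of $y_i$. The intervals $I_i=(k_i,k_{i+1})\cap\mathbb Z$ satisfy
$$L|I_i|=\begin{cases}\frac12(\kappa_i+\kappa_{i+1})\,n+O(\sqrt n),&1\le i<m,\\ (mM+1)\,n+O(\sqrt n),&i=0,m.\end{cases}\tag{11}$$

Call $k_i+B$, for $1\le i\le m$, the $i$th *core*. Let $S_i=\{j\omega:j\in k_i+B\}$, and define
$$w=\prod_{i=1}^mW_{S_i},\qquad w_i=\text{const}\cdot W_{S_i\setminus\{x_i\}}\prod_{i'\ne i}W_{S_{i'}},$$
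normalized by $w_i(x_i)=1$. The function $w_i$ and its gradient vanish at all other points of $\bigcup S_{i'}$.

By (9), (10) and Lemma 2, for all large $C_1$ we have
$$\|w_i\|_\rho\le K^C,\qquad |f(x_i)|+|\nabla f(x_i)-\nabla f(y_i)|\le K^Cn^{-\varepsilon_0/3},$$
with $C$ independent of $C_1$. Set
$$v_2=v_1-\sum_{i=1}^m f(x_i)w_i+\zeta w,\qquad 0\le\zeta\le K^{-1}.$$
On the cores, this changes the potential only at the sites $k_i$. So (7) still holds for $(u,x)=(v_2,x_i)$. Fix $C_1$ so large that, for every such $\zeta$,
$$\|v_2-v_1\|_\rho\le2K^{-1},\qquad f_{v_2}(x_i)=0,\qquad\widehat{\nabla f_{v_2}(x_i)}=\nabla Q(z_i)+o(1).\tag{12}$$
From now on constants may depend on $C_1$. A negligible quantity stays negligible when multiplied by a power of $n$.

We choose $\zeta$ by a Wegner-type monotonicity argument. Let $I_i^\circ$ be $I_i$ with the core sites removed. By (D1) and Lemma 2, $w(j\omega)\ge n^{-C_2}$ on $I_i^\circ$ for some constant $C_2$. The Schur complement of $H_{I_i}(v_2,0)-E$ onto $I_i^\circ$ is a symmetric matrix independent of $\zeta$, plus $\zeta\operatorname{diag}(w(j\omega))$. Each of its ordered eigenvalues thus increases with $\zeta$ at rate at least $n^{-C_2}$.

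There are $O(n)$ such eigenvalues in total, and $K\le n$. So for some $\zeta\in[0,K^{-1}]$ they all have modulus at least $n^{-C_2-3}$. Fix this $\zeta$. Block inversion and (7) give
$$\|(H_{I_i}(v_2,0)-E)^{-1}\|\le n^C\qquad(0\le i\le m).\tag{13}$$

### Step 4. Reduction to an $m\times m$ matrix

Put $u_\theta=v_2+\sum_{i=1}^m\theta_iw_i$ and $\Lambda=(k_0,k_{m+1})\cap\mathbb Z$. Restrict $(y,\theta)$ to a complex ball of radius $n^{-C}$ about $0$, with $C$ large. On this ball, (13) holds for $H_{I_i}(u_\theta,y)$ up to a factor $2$, and $\|u_\theta-v\|_\rho\le K^{-1/4}$.

For $H(u_\theta,y)$, let $\Psi_i$ and $F_i(y,\theta)$ be the Schur vector and value at $k_i$ in the interval $I_{i-1}\cup\{k_i\}\cup I_i$. Extend $\Psi_i$ by zero. For $\chi\in\mathbb C^m$,
$$(H_\Lambda(u_\theta,y)-E)\sum_i\chi_i\Psi_i=\sum_i(J\chi)_i\,\delta_{k_i}.\tag{14}$$
Here $J$ is symmetric and tridiagonal, with diagonal entries $F_i$ and off-diagonal entries
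$$b_i=\pm\det(H_{I_i}(u_\theta,y)-E)^{-1}\qquad(1\le i<m).$$
After halving the ball, the first and second derivatives of $F_i$ and the logarithmic derivatives of $b_i$ are bounded by $n^C$. For real $(y,\theta)$, Lemma 3 and (11) give
$$|b_i|=e^{-(\kappa_i+\kappa_{i+1})n/2+o(n)}.\tag{15}$$

At $(y,\theta)=0$, the Schur vector of the $i$th core has negligible endpoint values, by (1) and (7). It therefore solves the equations for $\Psi_i$ up to a negligible error. By (13), it differs negligibly from $\Psi_i$. Using (1) and (12), we conclude that

* $F(0,0)$ is negligible;
* $\partial_\theta F(0,0)$ differs negligibly from the identity matrix;
* $\nabla_yF_i(0,0)$ differs negligibly from $\nabla f_{v_2}(x_i)$.

Apply the contraction principle to $\theta\mapsto\theta-F(0,\theta)+a$. For $a\in\mathbb R^m$ with $|a|\le n^{-C}$, where $C$ is large, we obtain a real solution $\theta(a)$ of $F(0,\theta(a))=a$. It is 2-Lipschitz in $a$, and $\theta(0)$ is negligible. With $g_i=\nabla_yF_i(0,\theta(0))$, we have
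$$\begin{aligned}\widehat g_i&=\nabla Q(z_i)+o(1),\\ F_i(y,\theta(a))&=a_i+g_i\cdot y+O\bigl(n^C|y|(|y|+|a|)\bigr).\end{aligned}\tag{16}$$

### Step 5. Making the determinant flat

Define functions $c_i(y,\theta)$ by $c_1=e^{\kappa_1n}$ and $c_ic_{i+1}b_i^2=1$. Let $c_i^0>0$ be their values at $(0,\theta(0))$. By (15),
$$c_i^0=e^{\kappa_in+o(n)}.$$
The three-term recurrence for tridiagonal determinants gives
$$c_1\cdots c_m\det J=\bigl[Y(c_1F_1)\cdots Y(c_mF_m)\bigr]_{11}.\tag{17}$$

Put $\xi_i=c_i^0e^{-2n}g_i$ at active positions, and $\xi_i=0$ at passive positions. We claim that, in each group, every signed coordinate vector is a combination $\sum\mu_i\xi_i$ with $\mu_i>0$ and $\log\mu_i=o(n)$.

Indeed, by (16) the vectors $\widehat g_i$ of a group converge to a basis and its negatives. They therefore satisfy a linear relation whose coefficients are all $1+o(1)$. Expand a nonzero vector $g$ in $d$ of the $\widehat g_i$ that converge to a basis, and add $C|g|$ times this relation. The resulting coefficients are positive and comparable to $|g|$. The claim follows, because $g\mapsto\widehat g$ and its inverse have norm at most $K^C$, and $c_i^0e^{-2n}=e^{o(n)}$ at active positions.

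Use these $\xi_i,\mu_i$ in (4). We obtain the exact identity
$$\Phi(s,t)=\prod_{i=1}^mY\bigl(\alpha_i(s)+\xi_i\cdot t\bigr),\tag{18}$$
where the $\alpha_i$ are real affine functions with $|\alpha_i(s)|\le e^{o(n)}$ for $|s|\le1$. The left side of (18) does not depend on $n$.

For real $|s|\le1$ and complex $|t|\le1$, take
$$a_i=\alpha_i(s)/c_i^0,\qquad\theta=\theta(a),\qquad y=e^{-2n}t .$$
Then $|a|\le e^{-n+o(n)}$. The bound on the logarithmic derivatives of $b_i$ gives $c_i=c_i^0(1+O(e^{-n+o(n)}))$. Together with (16), this yields
$$c_iF_i=\alpha_i(s)+\xi_i\cdot t+O(e^{-n+o(n)}).$$
At passive positions the linear term is absorbed in the error, because $\kappa_i=1$.

Since $m$ is fixed and all these quantities are at most $e^{o(n)}$, (17) and (18) imply, uniformly in $s$ and $t$,
$$D_n(s,t):=c_1\cdots c_m\det J=\Phi_{11}(s,t)+O(e^{-n+o(n)}).$$

The function $D_n$ is continuous, holomorphic in $t$, and real for real $t$. By Cauchy's estimates, its Taylor polynomial at $t=0$ defines a continuous $\mathcal J$-valued function of $s$ that converges uniformly to the map of Lemma 4. That map has nonzero Brouwer degree on a small ball about $0$. Hence, for large $n$, there is a real $s_n$ such that $D_n(s_n,\cdot)$ vanishes to order at least $M$ at $0$. As $D_n$ is uniformly bounded, the Schwarz lemma gives
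$$|D_n(s_n,t)|\le C|t|^M\qquad(|t|\le1).\tag{19}$$

Let $u$ be the potential $u_\theta$ corresponding to $s_n$. It is real, and $\|u-v\|_\rho\le K^{-1/4}\to0$.

### Step 6. Counting states

Put $h=e^{-mMn}$, and let $y$ be real with $|y|\le e^{-4mn}$. Then $|t|\le e^{-2mn}$. Since $c_i\ge1$, (19) gives $|\det J|\le Ce^{-2mMn}$.

If $J$ is invertible, then $|(J^{-1})_{1m}|=|b_1\cdots b_{m-1}|/|\det J|$. By (15), whether or not $J$ is invertible, there is therefore a unit vector $\chi$ with
$$\|J\chi\|\le e^{-2m(M-1)n}\le h/2 .$$

The vector $\varphi=\sum\chi_i\Psi_i$ is supported in $\Lambda$. It has norm at least $1$, because $\varphi(k_i)=\chi_i$. By (1), (11) and Lemma 3, its values at the two endpoints of $\Lambda$ have modulus at most $e^{-(mM+1)n+o(n)}$. Thus (14) gives, on the whole line,
$$\|(H(u,y)-E)\varphi\|\le h\|\varphi\|.\tag{20}$$

Now keep $n$ and $u$ fixed. The integers $j$ with $\operatorname{dist}(j\omega,0)\le e^{-4mn}$ have density at least $ce^{-4mdn}$. Each gives a vector supported in $j+\Lambda$ that satisfies (20) for $H(u,0)$.

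Keep every $(|\Lambda|+2)$th of these integers. The corresponding vectors have disjoint supports, and so do their images under $H(u,0)-E$. Hence (20) holds on their linear span. The min–max principle, applied to $(H_I(u,0)-E)^2$ on long intervals $I$, now gives
$$\nu_u([E-h,E+h])\ge\frac{c\,e^{-4mdn}}{|\Lambda|+2}\ge e^{-5mdn}=h^{5d/M}$$
for large $n$, since $|\Lambda|=O(n)$. As $\ell\to\infty$ we have $u\to v$ and $h\to0$. This proves Theorem 2. ∎
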